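\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}
\usepackage[capitalize,nameinlink]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbf{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\phi}{\varphi}
\newcommand{\kmpipe}{\texttt{$k$-means$||$}}

\title{Sharp Round Complexity of Combinatorial Auctions\\ with XOS Bidders}
\author{Claude}
\date{Autonomous unpublished manuscript}

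\begin{document}
\maketitle

\begin{abstract}
We determine how many rounds of polynomial communication are needed to allocate $m$ items among XOS bidders.
A constant fraction of the optimal welfare becomes attainable at $(1\pm o(1))\log m/\log\log m$ rounds.
To get within $\eps$ of the best possible fraction $1-1/\e$, $\Theta(\eps^{-1}\log m/\log\log m)$ rounds are necessary and sufficient.
This closes the gap between the polylogarithmic approximation in $O(\log m)$ rounds of Dobzinski, Nisan and Oren (STOC 2014) and the lower bound of Assadi (EC 2017).
\end{abstract}

\section{Introduction}

Welfare maximization is a basic problem of market design.
There are $m$ items and $n$ bidders, bidder $i$ privately knows her value $v_i(S)$ for every bundle $S$, and we want disjoint bundles $S_1,\dots,S_n$ that maximize
\[
\sum_{i=1}^n v_i(S_i).
\]
A valuation is too large to be reported in full, so the bidders have to interact.

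For XOS valuations, a class that contains all submodular ones, the power of unlimited interaction is well understood.
Polynomial communication suffices for a $1-1/\e$ fraction of the optimal welfare \cite{DS06,Feige09}, and any larger constant fraction requires exponential communication \cite{DNS10}.
These protocols, however, take polynomially many rounds.

Dobzinski, Nisan and Oren \cite{DNO14} asked how much interaction is really needed.
They gave an $\tilde O(r\,m^{1/(r+1)})$-approximation in $r$ rounds, and hence a polylogarithmic approximation in $O(\log m)$ rounds.
Assadi \cite{Assadi17} proved that $\Omega(\log m/\log\log m)$ rounds are necessary for such a guarantee, and noted that a factor of $\log\log m$ separates the two bounds.
For constant approximation the gap is much wider: we know of no published protocol with polylogarithmically many rounds.

\paragraph{Our contribution}
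We settle the round complexity of constant approximation for XOS bidders.
Suppose that the protocol has $c\log m/\log\log m$ rounds, for a constant $c$.
\begin{itemize}
\item If $c\le 1$, every protocol obtains a vanishing fraction of the optimal welfare in the worst case.
\item If $c>1$, the best attainable fraction lies, up to $o(1)$, between
\[
(1-1/\e)(1-1/c)\qquad\text{and}\qquad 1-\e^{-(1-1/c)} .
\]
In particular, for every fixed $\eps$ the fraction $1-1/\e-\eps$ takes $\Theta(\eps^{-1}\log m/\log\log m)$ rounds.
\item If $c>1$ and the output may be a fractional allocation, that is, a solution of the configuration LP, then the best attainable fraction is exactly $1-1/c$, up to $o(1)$.
\end{itemize}
The protocol is deterministic and works for any number of bidders.
The lower bound holds for randomized protocols with messages of $\exp(m^{o(1)})$ bits.

The main idea comes from the analysis of the clustering algorithm \kmpipe{} \cite{Bahmani12} by Rozho\v{n} \cite{Rozhon20}.
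He treats a sampling round as a weighted balls into bins process, and shows that each round either settles many bins or improves a potential by a polylogarithmic factor.
Balancing the two outcomes saves a doubly logarithmic factor in the number of rounds.
In our setting the bins are slices of items, the bidders throw the balls, and the potential is the weight that a bin gives to its rightful owner.

We explain this in \cref{sec:simple}, where we already get a constant approximation for every $c>1$.
In \cref{sec:upper} we remove a factor of $2$ from the guarantee, and in \cref{sec:lower} we prove the lower bound.

\section{Background and Notation}

Logarithms are natural and $[k]=\{1,\dots,k\}$.
A valuation $v$ is \emph{XOS} if there is a nonempty finite set of vectors $a\in\mathbb R_{\ge0}^m$, called \emph{clauses}, such that $v(S)=\max_a a(S)$, where $a(S)=\sum_{j\in S}a_j$.
We assume that the entries of clauses are $\beta$-bit integers.
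We write $\OPT$ for the optimal welfare.

A \emph{fractional allocation} consists of numbers $x_{i,S}\ge0$, indexed by bidders $i$ and nonempty bundles $S$, such that
\[
\sum_S x_{i,S}\le 1\quad\text{for every bidder $i$},\qquad
\sum_i\sum_{S\ni j}x_{i,S}\le1\quad\text{for every item $j$}.
\]
Its value is $\sum_{i,S}x_{i,S}v_i(S)$.
The maximum value is denoted by $\LP$, and $\LP\ge\OPT$.

\subsection{Protocols}
We use the blackboard model of \cite{DNO14,Assadi17}.
In each of $r$ rounds, all bidders simultaneously post a message that depends on their own valuation and on the earlier rounds.
A referee then computes the output from the blackboard.
Randomized protocols may use public and private coins.
A protocol \emph{obtains a fraction} $\rho$ if its expected welfare is at least $\rho\cdot\OPT$ on every input.
For fractional outputs we compare with $\LP$ instead.
As in those papers, incentives and local computation are not part of the model.

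\subsection{From Items to Bins}
\label{sec:bins}
In our $r$-round protocols, each bidder first rounds the nonzero entries of her clauses down to the grid $\tau_h=(1+1/r)^h$, $h=0,1,\dots$
This loses a factor of at most $1+1/r$, which our error terms absorb.
Until the end of \cref{sec:upper}, clauses, valuations and $\LP$ refer to the rounded instance.

A \emph{bin} is a pair $\omega=(j,h)$, where $j$ is an item and $\tau_h\le 2^\beta$.
Its \emph{size} is $\mu(\omega)=\tau_h-\tau_{h-1}$, with $\tau_{-1}=0$.
The set $\Omega$ of bins has $O(mr\beta)$ elements.
For a function $f$ on $\Omega$ we write $\int f=\sum_\omega\mu(\omega)f(\omega)$, and operations on such functions are pointwise.

A clause $a$ \emph{hits} the bins in $R(a)=\{(j,h):\tau_h\le a_j\}$.
The bins of item $j$ that are hit have total size $a_j$.
Let $P_i$ be the convex hull of the vectors $\one_{R(a)}$ over the clauses $a$ of bidder $i$.
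Thus a point of $P_i$ lists the probabilities with which a random clause of $i$ hits the bins.

It suffices to find random clauses that put enough load on the bins.
The second part of the next lemma is the rounding of Dobzinski and Schapira \cite{DS06}.

\begin{lemma}
\label{lem:round}
Suppose that the referee knows a distribution over clauses of each bidder $i$, with hitting probabilities $X_i\in P_i$.
Let $Y=\sum_iX_i$ and $V=\int\min(1,Y)$.
Then he can deterministically find a fractional allocation of value at least $V$, and an allocation of welfare at least $(1-1/\e)V$.
\end{lemma}
\begin{proof}
For each item $j$, order the pairs (bidder, clause $a$) by decreasing $a_j$.
Accept their probability mass in this order until one unit is accepted or no mass is left; the last pair may be accepted partially.
The accepted mass with $a_j\ge\tau_h$ is $\min(1,Y(j,h))$.
Now let every bidder draw a clause $a$, and put each item $j$ into her bundle $S$ with probability equal to the fraction of this pair that $j$ accepted.
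The distributions of the bundles form a fractional allocation.
Since $v_i(S)\ge a(S)$, its value is at least $V$.

For the second claim, draw the clauses independently and give each item to the bidder whose clause has the largest entry on it.
The welfare is at least the total size of the bins that are hit.
Its expectation is therefore at least $\int(1-\e^{-Y})\ge(1-1/\e)V$.
The referee can try all outcomes and keep the one that hits the largest total size.
\end{proof}

\subsection{Other Related Work}
Besides their $r$-round protocol, Dobzinski et al.\ \cite{DNO14} proved that one round cannot give an $m^{1/4-\eps}$-approximation.
Alon et al.\ \cite{ANRW15} proved multi-round lower bounds for unit-demand bidders with short messages, and asked for such bounds in combinatorial auctions.
Assadi \cite{Assadi17} answered with a lower bound of roughly $m^{1/(2r+1)}/r$ on the ratio for estimating the welfare of XOS bidders.
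This bound becomes trivial at about $\frac12\log m/\log\log m$ rounds.
Our lower bound builds on his recursive construction and on the round elimination in both papers.
The protocol of \cite{DNO14} also handles subadditive bidders, whereas ours is specific to XOS.

Several ingredients of our protocol have appeared elsewhere.
Braverman, Mao and Weinberg \cite{BMW18} summarize a valuation by clauses that maximize a concave function of the hitting probabilities.
Multiplicative limits on the growth of each agent's usage occur in distributed flow algorithms \cite{AKR07}.
The update in \cref{sec:upper} is a form of multiplicative weights \cite{AHK12}.
A balancing argument similar to that of \cite{Rozhon20} was used earlier for distributed vertex cover \cite{BCS17}.

\section{Warm-up: a Simple Protocol}
\label{sec:simple}

Think of a round as follows.
Every bidder throws a random clause at the bins, and we want the load of the bins, averaged over the rounds, to be close to $1$.
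The danger is that all bidders aim at the same few bins.
Each bin therefore gives every bidder a \emph{weight}, and a bidder gets no credit for hitting the bin with probability more than $K$ times her weight.
If she reaches this cap and the bin is not crowded, her weight grows by a factor close to $K$.

The cap $K$ can be almost as large as $r$, since a load of $K$ in one round is still small after averaging over $r$ rounds.
This is the source of the $\log\log m$ saving.
We set
\[
\delta=\frac1{\log r},\qquad K=\delta^2r,\qquad
\lambda=\frac{\log m}{r\log r},\qquad \theta=\frac{\log\log r}{\log r}.
\]
For $r=(c+o(1))\log m/\log\log m$ we have $\lambda=1/c+o(1)$ and $\theta=o(1)$.
We assume that $\lambda\le1$, as our claims are empty otherwise.
We also assume that $r$ exceeds an absolute constant, so that $\delta\le1/2$ and $\delta^3r\ge4$.
In particular, $K\ge1/\delta$.

The protocol is \cref{alg:main}.
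It uses a rule that computes from the earlier rounds a \emph{worth} $g^t(\omega)\in[0,1]$ for every bin.

\begin{algorithm}[tb]
\caption{Capped bidding}
\label{alg:main}
{\bfseries Require} \# rounds $r$, a rule for the worths $g^t$
\begin{algorithmic}[1]
\STATE $w_i^1\leftarrow 1/m$ for all bidders $i$ and all bins
\FOR{$t\leftarrow1,\dots,r$}
\STATE Each bidder $i$ announces a point $X_i^t\in P_i$ maximizing $\int g^t\min(X_i^t,Kw_i^t)$
\STATE $Y^t\leftarrow\sum_iX_i^t$ and $Z^t\leftarrow\min(Y^t,K)$
\STATE $w_i^{t+1}\leftarrow\frac12\left(w_i^t+X_i^t/(Y^t+1)\right)$ for all bidders $i$
\ENDFOR
\STATE {\bfseries Return} the result of \cref{lem:round} for the averages $\frac1r\sum_tX_i^t$
\end{algorithmic}
\end{algorithm}

No real numbers have to be sent.
By Carath\'eodory's theorem, some maximizer in line 3 is supported on at most $|\Omega|+1$ clauses, and the bidder posts only these clauses.
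Her objective is public, so everybody can maximize it over the distributions on the posted clauses, breaking ties by a fixed rule.
We take $X_i^t$ to be the result, which is still a maximizer over $P_i$.
Messages thus have $\poly(m,r,\beta)$ bits.

Write $\bar Z=\frac1r\sum_tZ^t$.
The quantity $V$ of \cref{lem:round} for the averages satisfies
\begin{equation}
\label{eq:V}
V\ge\int\min(1,\bar Z).
\end{equation}

We first show that a bidder does not neglect the bins in which she is below her cap.

\begin{lemma}
\label{lem:response}
For every round $t$, bidder $i$ and clause $a$ of $i$,
\[
\int g^t\,\one_{R(a)}\,\one[X_i^t<Kw_i^t]\le\int g^t\min(X_i^t,Kw_i^t).
\]
\end{lemma}
\begin{proof}
Write $X=X_i^t$ and $C=Kw_i^t$, and let $X'=(1-\gamma)X+\gamma\one_{R(a)}\in P_i$.
For small enough $\gamma>0$,
\[
\min(X',C)\ge(1-\gamma)\min(X,C)+\gamma\,\one_{R(a)}\one[X<C].
\]
Indeed, in a bin with $X<C$ we still have $X'<C$, and equality holds.
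In any other bin the left side is at least $(1-\gamma)C$.
Multiply by $g^t$ and integrate.
By the optimality of $X$, the left side becomes at most $\int g^t\min(X,C)$.
Rearranging and dividing by $\gamma$ gives the claim.
\end{proof}

Next we show that the cap is rarely reached in bins that are not crowded.

\begin{definition}[Boosts]
Bidder $i$ is \emph{boosted} at bin $\omega$ in round $t$ if $X_i^t(\omega)\ge Kw_i^t(\omega)$ and $Y^t(\omega)<1/\delta$.
\end{definition}

\begin{lemma}
\label{lem:boost}
Each bidder is boosted at each bin in at most $(\lambda+O(\theta))r$ rounds.
\end{lemma}
\begin{proof}
The weight starts at $1/m$.
It never exceeds $1$, because $X_i^t\le Y^t$.
Every round multiplies it by at least $1/2$, and a boost multiplies it by at least
\[
\frac12\cdot\frac{K}{1/\delta+1}\ge\frac12\cdot\frac{\delta^3r}{2}.
\]
The number $B$ of boosts therefore satisfies $2^{-r}(\delta^3r/2)^B\le m$.
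Using $\lambda\le1$, we get
\[
B\le\frac{\log m+r\log2}{\log r-3\log\log r-\log2}=(\lambda+O(\theta))r.\qedhere
\]
\end{proof}

To compare with the optimum, fix an optimal fractional allocation $x^*$.
For each $i$ and $S$ fix a clause $a_{i,S}$ with $a_{i,S}(S)=v_i(S)$.
Define the \emph{share} of bidder $i$ in the bin $(j,h)$, and her \emph{mass}, by
\[
\phi_i(j,h)=\sum_{S\ni j}x^*_{i,S}\,\one_{R(a_{i,S})}(j,h),\qquad s_i=\sum_Sx^*_{i,S}.
\]
The total share $\phi=\sum_i\phi_i$ satisfies $\phi\le1$ and $\int\phi=\LP$.
Also $s_i\le1$, and $\sum_is_i\le m$ since the bundles are nonempty.
Thus $\sum_is_iw_i^1\le1$.
As $\sum_is_iX_i^t\le Y^t$, induction on $t$ gives
\begin{equation}
\label{eq:weights}
\sum_is_iw_i^t\le1\qquad\text{in every bin and round.}
\end{equation}
This is the reason why the number of bidders plays no role.

We can now state the dichotomy.
In each round, the remaining worth of the optimum is paid for either by load on the bins or by boosts of their owners.

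\begin{proposition}
\label{prop:main}
Let $\Delta_t=\sum_i\int\phi_i\,\one[\text{$i$ is boosted in round $t$}]$.
For any rule for the worths and every round $t$,
\begin{equation}
\label{eq:dichotomy}
\int g^t\phi\le(1+\delta)\int g^tZ^t+\Delta_t .
\end{equation}
Consequently,
\begin{equation}
\label{eq:master}
(1-\lambda-O(\theta))\,\LP\le\frac{1+\delta}{r}\int\sum_{t=1}^r\left(g^tZ^t+(1-g^t)\phi\right).
\end{equation}
\end{proposition}
\begin{proof}
The left side of \eqref{eq:dichotomy} is a sum over pairs $(i,\omega)$.
Each pair falls into at least one of three cases.
\begin{enumerate}
\item \emph{The bidder is below her cap:} $X_i^t(\omega)<Kw_i^t(\omega)$.
Apply \cref{lem:response} to each clause $a_{i,S}$, multiply by $x^*_{i,S}$, and sum.
These pairs contribute at most
\[
\int g^t\sum_is_i\min(X_i^t,Kw_i^t)\le\int g^t\min(Y^t,K)=\int g^tZ^t,
\]
where we used $s_i\le1$ and \eqref{eq:weights}.
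\item \emph{The bin is crowded:} $Y^t(\omega)\ge1/\delta$.
Since $K\ge1/\delta$, we have $\phi(\omega)\le1\le\delta Z^t(\omega)$.
These pairs contribute at most $\delta\int g^tZ^t$.
\item \emph{The bidder is boosted at $\omega$.}
These pairs contribute at most $\Delta_t$, as $g^t\le1$.
\end{enumerate}
This proves \eqref{eq:dichotomy}.
Add $\int(1-g^t)\phi$ to both sides, so that the left side becomes $\LP$, and average over $t$.
By \cref{lem:boost}, $\sum_t\Delta_t\le(\lambda+O(\theta))\,r\,\LP$, which gives \eqref{eq:master}.
\end{proof}

It remains to choose the worths.
The simplest rule ignores a bin once it has received enough load.

\begin{definition}[Settled bins]
A bin $\omega$ is \emph{settled} in round $t$ if $\sum_{t'<t}Z^{t'}(\omega)\ge r$.
\end{definition}

\begin{theorem}
\label{thm:simple}
Let $g^t$ be $0$ on settled bins and $1$ on the others.
Then \cref{alg:main} finds an allocation of welfare at least $\frac12(1-1/\e)(1-\lambda-O(\theta))\,\OPT$.
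\end{theorem}
\begin{proof}
Fix a bin.
Its total load over the rounds in which it is not settled is at most $r+K$.
Hence
\[
\sum_tg^tZ^t\le\min(r\bar Z,\,r+K)\le(1+\delta^2)\,r\min(1,\bar Z).
\]
If the bin is ever settled, then $\bar Z\ge1$.
So in all cases $\sum_t(1-g^t)\phi\le r\min(1,\bar Z)$.
By \eqref{eq:V}, the right side of \eqref{eq:master} is at most $(1+\delta)(2+\delta^2)V$.
Now apply \cref{lem:round}.
\end{proof}

\subsection{Additional Remarks}

\begin{remark}
The referee can compute $V$.
Hence the protocol also gives a certified estimate of the optimal welfare, with no extra round.
This is not automatic, since estimation can be harder than allocation when the number of rounds is fixed \cite{BMW18}.
\end{remark}

\begin{remark}
An integer-valued monotone submodular valuation is XOS, with the vectors of marginal values along the orderings of the items as clauses.
Our upper bounds therefore apply to submodular bidders as well.
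\end{remark}

\section{Sharp Analysis: Upper Bound}
\label{sec:upper}

\paragraph{Intuition}
The proof of \cref{thm:simple} charges a settled bin twice: once for the load that settled it, and once for the rounds in which it is then ignored.
We avoid this by settling bins gradually and reversibly.
The worth of a bin goes down when its load exceeds $1$, and it recovers when the load is below $1$.
The steps must be small compared with $1/K$, so that no single round matters much.
They must also be large compared with $1/r$, so that the worth has time to adjust.
Both requirements can be met because $K=o(r)$.

Let $\eta=1/(\delta r)$, so that $\eta K=\delta$ and $1/\eta=\delta r$.
We use the rule
\begin{equation}
\label{eq:worth}
g^1=1,\qquad g^{t+1}=\min\left(1,\;g^t\left(1-\eta(Z^t-1)\right)\right).
\end{equation}

\begin{proposition}
\label{prop:fine}
Under the rule \eqref{eq:worth}, every bin satisfies $g^t\in(0,1]$ and
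\[
\sum_{t=1}^r\left(g^tZ^t+(1-g^t)\phi\right)\le(1+\delta)\,r\min(1,\bar Z)+\eta r\phi .
\]
\end{proposition}
\begin{proof}
Put $u_t=\eta(Z^t-1)$.
As $0\le Z^t\le K$ and $K\ge1$, we have $|u_t|\le\delta\le1/2$.
In particular, the worths stay positive.
We bound the sum in two ways, one for each term of the minimum.

First, $g^{t+1}\le g^t-g^tu_t$ gives $\sum_tg^tu_t\le1$.
Using $\phi\le1$, the sum is at most
\[
\sum_t(g^tZ^t+1-g^t)=r+\frac1\eta\sum_tg^tu_t\le(1+\delta)r .
\]

Second, consider $\psi(x)=x-1-\log x$, which is nonnegative and vanishes at $1$.
Since $-\log(1-u)\le u+u^2$ for $|u|\le1/2$,
\[
\psi(g^{t+1})\le\psi\left(g^t(1-u_t)\right)\le\psi(g^t)+(1-g^t)u_t+u_t^2 .
\]
Sum over $t$, use $\psi(g^1)=0\le\psi(g^{r+1})$, and divide by $\eta$.
This yields
\[
\sum_t(1-g^t)(1-Z^t)\le\eta\sum_t(Z^t-1)^2\le\eta\sum_t(KZ^t+1)=\delta r\bar Z+\eta r .
\]
By the identity $gZ+1-g=Z+(1-g)(1-Z)$, we conclude that
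\[
\sum_t(g^tZ^t+1-g^t)\le(1+\delta)r\bar Z+\eta r .
\]
We also have $\sum_tg^tZ^t\le r\bar Z$.
Combining the last two inequalities with coefficients $\phi$ and $1-\phi$ bounds our sum by $(1+\delta)r\bar Z+\eta r\phi$.
\end{proof}

\begin{theorem}
\label{thm:upper}
There is a deterministic $r$-round protocol for any number of XOS bidders, with messages of $\poly(m,r,\beta)$ bits, that finds a fractional allocation of value at least
\[
\left(1-\frac{\log m}{r\log r}-O\left(\frac{\log\log r}{\log r}\right)\right)\LP ,
\]
and an allocation whose welfare is at least $1-1/\e$ times this bound.
\end{theorem}
\begin{proof}
Run \cref{alg:main} with the rule \eqref{eq:worth}.
Integrate the bound of \cref{prop:fine} and substitute it into \eqref{eq:master}.
By \eqref{eq:V} and $\int\phi=\LP$,
\[
(1-\lambda-O(\theta))\,\LP\le(1+\delta)^2V+(1+\delta)\eta\,\LP .
\]
The numbers $\delta$ and $\eta$ are $O(\theta)$, and so is the loss $1/r$ from \cref{sec:bins}.
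\Cref{lem:round} finishes the proof.
\end{proof}

In particular, $\lceil\log m\rceil$ rounds already give a $1-1/\e-o(1)$ fraction of the optimal welfare.

\section{Sharp Analysis: Lower Bound}
\label{sec:lower}

We now show that the loss $\lambda$ in \cref{thm:upper} cannot be avoided.

\begin{theorem}
\label{thm:lower}
Fix $c\ge1$ and let $r=(c+o(1))\log m/\log\log m$.
Consider a randomized $r$-round protocol in which each message has $b\le\exp(m^{o(1)})$ bits.
There is an instance with $m$ items and at most $m$ XOS bidders, whose clauses have entries in $\{0,1\}$, on which the following holds.
\begin{enumerate}
\item If the protocol outputs an allocation, its expected welfare is at most $(1-\e^{-(1-1/c)}+o(1))\,\OPT$.
\item If it outputs a fractional allocation, its expected value is at most $(1-1/c+o(1))\,\LP$.
\end{enumerate}
\end{theorem}

A protocol may stay idle, so the case $c=1$ also gives an $o(1)$ bound for every smaller number of rounds.

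\paragraph{Intuition}
As in \cite{Assadi17}, each bidder has one planted clause, hidden at the end of a path in a tree of decoys.
One round reveals only one step of the path.
In that construction every decoy is nearly useless, and each level of the tree multiplies the number of items.
We make two changes.

First, a level multiplies the number of items by only $r^{1+o(1)}$.
So there is room for $D\approx\log m/\log\log m$ levels.
Second, to go beyond $D$ levels, we split the items into rows and let each row take part in only $D$ of the $r$ levels.
A decoy is then useless in a $D/r$ fraction of the rows, and it behaves like a random clause in the others.
The loss that random clauses suffer from collisions is what also drives the $1-1/\e$ bound of \cite{DNS10}.

\paragraph{Concentration and information}
We use three standard facts.
McDiarmid's inequality \cite{McDiarmid89} says that if $F$ is a function of $\ell$ independent variables, and changing one of them changes $F$ by at most $1$, then $\Pr[F>\E F+\gamma\ell]\le\e^{-2\gamma^2\ell}$.
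The other two facts can be found in \cite{CT06}.
If $E_1,\dots,E_N$ are independent and $M$ is a $b$-bit string, then $\sum_fI(M;E_f)\le b$.
By Pinsker's and Jensen's inequalities, the expected total variation distance between the law of $M$ given $E$ and the law of $M$ is at most $\sqrt{I(M;E)}$.
Both facts also hold conditionally on further variables.

\subsection{The Instance}
Set
\[
q=\lceil\log r\rceil,\quad G=rq^2,\quad L=G+q-1,\quad N=b\,(rmq)^2,\quad k=rq^2\lceil\log N\rceil .
\]
Let $D$ be the largest integer such that $D\le r$ and $kqL^D\le m$.
We have $kq=m^{o(1)}$ and $\log L=(1+o(1))\log\log m$.
Therefore
\begin{equation}
\label{eq:D}
D/r=1/c+o(1).
\end{equation}

The items are the tuples $(z,y_1,\dots,y_{D+1})\in[k]\times[L]^D\times[q]$, padded to $m$ by worthless items that we ignore.
We call $z$ the \emph{row} of the item.
The bidders are the tuples $i=(i_1,\dots,i_{D+1})\in[G]^D\times[q]$, so $n=qG^D\le m$.

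Row $z$ is \emph{active} at the $D$ \emph{levels} $t\in[r]$ that are congruent to $z+1,\dots,z+D$ modulo $r$.
Since $r$ divides $k$, exactly $kD/r$ rows are active at each level.
If $t$ is the $d$-th smallest level at which $z$ is active, we write $d(t,z)=d$.

We define a random profile of inputs $J^t=(J_i^t)_i$ for $t=r+1,r,\dots,1$.
To define $J^{r+1}$, choose independent uniform permutations $\pi_z$ of $[q]$, one for each row, and let $J_i^{r+1}=(\pi_z(i_{D+1}))_{z\in[k]}$.
Given $J^{t+1}$, we build $J^t$ with fresh randomness as follows.
\begin{enumerate}
\item Choose a uniform index $f_t^*\in[N]$.
For every row $z$ active at $t$, choose an independent uniform permutation $\sigma_{t,z}$ of $[L]$.
Let $W_t$ denote all of these choices.
\item In such a row, the \emph{private label} of bidder $i$ is $\sigma_{t,z}(i_{d(t,z)})$.
The \emph{common labels} are $\sigma_{t,z}(G+1),\dots,\sigma_{t,z}(L)$.
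Let $A_{i,z}$ be the unordered set of these $q$ labels, and let $A_i$ be the list of the sets $A_{i,z}$ over the active rows.
\item The input $J_i^t$ consists of $A_i$ and of $N$ \emph{entries} $E_{i,1},\dots,E_{i,N}$.
Each entry contains one label for each active row, and a \emph{child}, which is an input of level $t+1$.
\begin{itemize}
\item Entry $f_t^*$ contains the private labels of $i$ and the child $J_i^{t+1}$.
\item Every other entry contains uniform labels from the sets $A_{i,z}$, and a child drawn from the marginal law of $J_i^{t+1}$.
All these draws are independent, also across bidders.
\end{itemize}
\end{enumerate}
Given $A_i$, the private labels of $i$ are independent and uniform in the sets $A_{i,z}$.
This gives the key property of the construction:
\begin{equation}
\label{eq:iid}
\text{given $A_i$, the entries $E_{i,1},\dots,E_{i,N}$ are i.i.d.\ and independent of $f_t^*$.}
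\end{equation}

Bidder $i$ receives $J_i^1$, which we view as a tree of depth $r$.
Each path $(f_1,\dots,f_r)\in[N]^r$ defines one of her clauses: a set with one item from each row, each item having value $1$.
In row $z$ the item is $(z,y_1,\dots,y_{D+1})$.
Here $y_{d(t,z)}$ is the label of row $z$ in the $t$-th entry along the path, and $y_{D+1}$ is coordinate $z$ of the vector at the end of the path.
The clause of the path $(f_1^*,\dots,f_r^*)$ is \emph{planted}, and all other clauses are \emph{decoys}.

An item of row $z$ is a \emph{core} item if $y_{d(t,z)}\in\sigma_{t,z}([G])$ for all levels $t$ at which $z$ is active.
There are $kn$ core items, and the planted clauses partition them.
No bidder has value above $k$, so $\OPT=\LP=kn$.
The number of other items is
\begin{equation}
\label{eq:noncore}
kn\left((1+(q-1)/G)^D-1\right)\le kn\,(\e^{1/q}-1)\le 2kn/q .
\end{equation}

\subsection{Decoys Cover Little}
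Let $\kappa=1-D/r+1/q$.

\begin{lemma}
\label{lem:decoys}
With probability at least $1-1/q$, both of the following hold.
\begin{enumerate}
\item Every decoy contains at most $(\kappa+1/q)k$ core items.
\item For every choice of one decoy per bidder, their union contains at most
$\left(1-\e^{-\kappa q/(q-1)}+1/q\right)kn$ core items.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition on $W_1,\dots,W_r$ and $J^{r+1}$, which fixes the core items.
For each bidder fix a path other than the planted one.
Consider one such path, and let $t$ be the first level with $f_t\ne f_t^*$.
\begin{itemize}
\item Its labels at the levels before $t$ are fixed by the conditioning.
\item Its labels at level $t$ are independent and uniform in the sets $A_{i,z}$.
\item The rest of the path lies in a child drawn afresh from the marginal law.
In that law, any fixed entry has independent uniform labels in $[L]$ and an independent child, which again has the marginal law.
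So the later labels are uniform in $[L]$, the final coordinates are uniform in $[q]$, and all of them are independent.
\end{itemize}
Different bidders use independent draws.
Hence the $kn$ items of the chosen decoys, one for each bidder and row, are mutually independent.

Each set $A_{i,z}$ has exactly one element in $\sigma_{t,z}([G])$.
So in a row active at $t$, the decoy has a core item with probability at most $1/q$.
The expected number of core items in the decoy is therefore at most $\kappa k$.
By McDiarmid's inequality, the first claim fails for this decoy with probability at most $\e^{-2k/q^2}\le N^{-2r}$.

Let $p_{ij}$ be the probability that the decoy of bidder $i$ contains the core item $j$.
The last coordinate is uniform, so $p_{ij}\le1/q$, and thus $1-p_{ij}\ge\e^{-p_{ij}q/(q-1)}$.
Moreover, $\sum_{i,j}p_{ij}\le\kappa kn$.
By concavity, the expected number of core items in the union is
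\[
\sum_j\Big(1-\prod_i(1-p_{ij})\Big)\le kn\left(1-\e^{-\kappa q/(q-1)}\right).
\]
By McDiarmid's inequality, the second claim fails for this choice of decoys with probability at most $\e^{-2kn/q^2}\le N^{-2rn}$.

There are at most $nN^r$ decoys and at most $N^{rn}$ choices.
The total failure probability is at most $(n+1)/N\le1/q$.
\end{proof}

\subsection{Planted Clauses Stay Hidden}
The next lemma is a round elimination argument in the style of \cite{ANRW15,Assadi17}.

\begin{lemma}
\label{lem:elim}
Let $1\le t\le r+1$.
Run a randomized protocol with $r+1-t$ rounds and $b$-bit messages on $J^t$, and let $\Out$ be any function of the blackboard and the public coins.
Then the law of $(J^{r+1},W_t,\dots,W_r,\Out)$ is within total variation distance $(r+1-t)\,n\sqrt{b/N}$ of a law in which $J^{r+1}$ has its original distribution and is independent of the other variables.
\end{lemma}
\begin{proof}
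We use downward induction on $t$.
For $t=r+1$ there is no communication, and the claim is clear.

Let $t\le r$.
Let $\xi$ denote all coins of the protocol, which we may take to be public.
The first message $M_i$ of bidder $i$ is a function of $J_i^t$ and $\xi$.
Write $E_i^*=E_{i,f_t^*}$.
By \eqref{eq:iid},
\begin{equation}
\label{eq:info}
I(M_i;E_i^*\mid A_i,\xi,f_t^*)=\frac1N\sum_{f=1}^NI(M_i;E_{i,f}\mid A_i,\xi)\le\frac bN .
\end{equation}
Let $Q_i$ be the law of $M_i$ given $(A_i,\xi,f_t^*,E_i^*)$.
Let $Q_i'$ be the law of $M_i$ given $(A_i,\xi,f_t^*)$.
By \eqref{eq:info}, the expected distance between $Q_i$ and $Q_i'$ is at most $\sqrt{b/N}$.

We now define a protocol with one round fewer that runs on $J^{t+1}$.
\begin{enumerate}
\item With public coins, sample $\xi$ and $W_t$.
Then sample independent messages $M_i\sim Q_i'$, again publicly.
This is possible because $W_t$ determines $A_i$ and $f_t^*$.
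\item Bidder $i$ forms $E_i^*$ from $W_t$ and her input $J_i^{t+1}$.
She privately samples her other entries from their law given $(A_i,\xi,f_t^*,E_i^*,M_i)$, or arbitrarily if this condition has probability zero.
\item The bidders run the original protocol from its second round, with $(M_i)_i$ as the first round.
The output is $(W_t,\Out)$.
\end{enumerate}

Compare this simulation with the real execution.
In both, $\xi$, $W_t$ and all the data of the levels after $t$ have the same joint law.
Condition on these variables.
In the real execution the inputs $J_i^t$ are then independent, so the first messages are independent with laws $Q_i$.
In the simulation they are independent with laws $Q_i'$.

Now condition on the first messages as well.
In the real execution the inputs remain independent, since each message depends on one input only, and they have exactly the laws used in step 2.
So the two experiments differ only in the law of the first messages, and their distance is at most $n\sqrt{b/N}$.
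The induction hypothesis, applied to the simulation, completes the proof.
\end{proof}

\begin{proof}[Proof of \cref{thm:lower}]
Run the protocol on the random instance $J^1$.
We regard an allocation as a special fractional allocation $x$, and write $x_{ij}=\sum_{S\ni j}x_{i,S}$.
The value that can come from planted clauses is at most
\[
\Psi=\sum_i\ \sum_{j\text{ in the planted clause of }i}x_{ij}\ \in[0,kn].
\]
This is a function of $(J^{r+1},W_1,\dots,W_r,x)$.

Suppose for a moment that $J^{r+1}$ were independent of the other variables.
Given $W_1,\dots,W_r$ and $x$, the bidder whose planted clause contains a given core item would be uniform among $q$ bidders.
Since $\sum_ix_{ij}\le1$, we would have $\E\Psi\le kn/q$.
By \cref{lem:elim}, the true expectation satisfies
\[
\E\Psi\le kn\left(1/q+rn\sqrt{b/N}\right)\le2kn/q .
\]

For any bundle $S$, the value $v_i(S)$ is at most the sum of three terms:
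the number of non-core items in $S$,
the number of items of $S$ in the planted clause of $i$,
and the largest number of core items that $S$ shares with a decoy of $i$.
Weight these terms by $x_{i,S}$ and sum over $i$ and $S$.
The first terms give at most $2kn/q$ by \eqref{eq:noncore}, and the second terms give $\Psi$.

For the third terms, assume that the event of \cref{lem:decoys} holds.
Its failure adds at most $kn/q$ to the expected value.
For a fractional allocation, the third terms give at most $(\kappa+1/q)kn$.
For an allocation the bundles are disjoint, so the third terms give at most the number of core items in a union of one decoy per bidder.

Altogether, the expected value is at most $(\kappa+6/q)kn$ in the fractional case, and at most
\[
\left(1-\e^{-\kappa q/(q-1)}+6/q\right)kn
\]
for an allocation.
We have $q\to\infty$, and $\kappa=1-1/c+o(1)$ by \eqref{eq:D}.
Since $\OPT=\LP=kn$ on every instance in the support, one of these instances proves the theorem.
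\end{proof}

Solving the bounds of \cref{thm:upper,thm:lower} for $c$ gives the round complexity.

\begin{corollary}
Let $T=\log m/\log\log m$, and consider XOS bidders with polynomial communication.
\begin{enumerate}
\item For every fixed $\gamma>0$, a constant fraction of the optimal welfare can be obtained in $(1+\gamma)T$ rounds.
No constant fraction can be obtained in $(1+o(1))T$ rounds.
\item For every fixed $0<\eps<1-1/\e$, the number of rounds needed to obtain the fraction $1-1/\e-\eps$ lies between
\[
\left(\frac1{\log(1+\e\eps)}-o(1)\right)T\qquad\text{and}\qquad\left(\frac{1-1/\e}{\eps}+o(1)\right)T .
\]
\item For every fixed $0<\eps<1$, the number of rounds needed to find a fractional allocation of value $(1-\eps)\LP$ is $(1/\eps\pm o(1))T$.
\end{enumerate}
\end{corollary}

The two leading constants in the second part differ by a factor of at most $\e-1$, and both tend to $1$ as $\eps\to1-1/\e$.
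We do not determine the exact constant between them.

\end{document}
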